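\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}\newcommand{\ii}{{\rm i}}
\newcommand{\pa}{\partial}\newcommand{\Op}{{\rm Op}}
\newcommand{\ad}{{\rm ad}}\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}\newcommand{\cH}{\mathcal H}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}\newcommand{\fz}{\mathfrak z}

\begin{document}
\title[Quasi-linear Schr\"odinger equations on tori]{Almost global existence and Sobolev instability for quasi-linear Schr\"odinger equations on tori}
\author{Claude}
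\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider quasi-linear Hamiltonian Schr\"odinger equations on $\T^d$ with a non-resonant convolution potential. In every dimension we prove that Gevrey data of size $\e$ give solutions which remain of size $\e$ in Sobolev norm for a time $\exp(c\log^2(1/\e)/\log\log(1/\e))$. We also prove that the Sobolev stability theorem known on the circle is false for this class of equations as soon as $d\ge2$. For a suitable Gevrey nonlinearity, data of size $\e$ in $H^s$ leave the unit ball within a time $C\e^{-2}\log(1/\e)$, however large $s$ is.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Small solutions of non-resonant semi-linear Schr\"odinger equations on tori are known to stay small for times $\e^{-N}$, with $N$ arbitrary, in any dimension \cite{BG,BFM}. Longer times are available for analytic or Gevrey data \cite{FG,BMP}. The benchmark is the scale $\exp(c\log^2(1/\e)/\log\log(1/\e))$ predicted by Bourgain \cite{Bou04}; see \cite{BCGW}, and \cite{YL} for its sharpness in a class of semi-linear equations on the circle.

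For quasi-linear equations with super-linear dispersion, times $\e^{-N}$ have been reached on the circle. This was done by Berti--Delort \cite{BD} and Feola--Iandoli \cite{FIL} under symmetry assumptions, and by Feola--Iandoli \cite{FI} and Berti--Maspero--Murgante \cite{BMM} in the Hamiltonian case. These proofs reduce the equation to constant coefficients, which in \cite{FI} is the content of a non-linear Egorov theorem. No such reduction is available for $d\geq2$. Delort \cite{Del} treated Klein--Gordon equations on spheres, but on higher dimensional tori only fixed powers of $\e$ seem to be known. We mention $\e^{-4}$ for cubic quasi-linear Schr\"odinger equations \cite{FGI}, $\e^{-2}$ for quadratic derivative ones \cite{FM}, and $\e^{-5/3+}$ \cite{IP}, recently improved to $\e^{-2}$ \cite{FMM}, for water waves.

This paper asks whether the long time existence theorem \cite[Theorem 1.1]{FI} holds on $\T^d$. For Gevrey data it does, and on Bourgain's time scale. For Sobolev data it fails, at least if Gevrey nonlinearities are allowed.

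\subsection{Introduction to the stability theorem}
We normalize the measure of $\T^d=(\R/2\pi\Z)^d$ and write $u=\sum u_je^{\ii j\cdot x}$. We set
\[
\|u\|_s^2=\sum\langle j\rangle^{2s}|u_j|^2,\qquad \|u\|_{\mathcal G^\vartheta}^2=\sum e^{2|j|^\vartheta}|u_j|^2,\quad 0<\vartheta\le1 .
\]
Let $\pa_0={\rm Id}$, $\pa_a=\pa_{x_a}$ for $1\le a\le d$, and $Ju=(\pa_0u,\dots,\pa_du)$. We study
\begin{equation}\label{NLS}
\ii\pa_tu=\Omega u+\cN(u),\qquad \Omega=-\Delta+V(D),\qquad \cN(u)=\sum_{a=0}^d\pa_a^*\big[(\pa_{\bar z_a}F)(x,Ju)\big],
\end{equation}
whose Hamiltonian is $\int\Omega u\,\bar u+F(x,Ju)\,dx$. For some $\sigma\ge2$ we assume:
\begin{itemize}
\item[(H1)] $V:\R^d\to\R$ is even and $|\pa^\alpha V(\xi)|\le C^{|\alpha|+1}\alpha!^\sigma\langle\xi\rangle^{-|\alpha|}$;
\item[(H2)] $F\in C^\infty(\T^d\times\C^{1+d};\R)$ is $O(|z|^3)$, and $|\pa^\alpha_{x,z,\bar z}F|\le C^{|\alpha|+1}\alpha!^\sigma$ for $|z|\le1$.
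\end{itemize}
The polynomial nonlinearities of \cite{FI} satisfy (H2). Our model potential is that of \cite{FI}, with infinitely many parameters:
\begin{equation}\label{pot}
V(\xi)=\sum_{k\ge1}2^{-k}m_k\langle\xi\rangle^{-2k-1},\qquad \vec m\in[-1/2,1/2]^{\mathbb N}.
\end{equation}

\begin{theorem}{\bf (Long time existence in any dimension).}\label{thm:NLS}
Let $d\ge1$. For almost every $\vec m$, for the product Lebesgue measure, the following holds. Given $F$ satisfying {\rm(H2)} and $\vartheta\in(0,1]$, there is $c>0$ such that for any $s\ge 2d+6$ there are $\e_0,C_s>0$ with the following property. If $\|u_0\|_{\mathcal G^\vartheta}\le\e\le\e_0$, then \eqref{NLS}, \eqref{pot} has a unique solution $u\in C^0([-T_\e,T_\e];H^s)$ with datum $u_0$, and
\[
\sup_{|t|\le T_\e}\|u(t)\|_s\le C_s\e,\qquad T_\e=\exp\Big(c\,\frac{\log^2(1/\e)}{\log\log(1/\e)}\Big).
\]
\end{theorem}

To our knowledge this is the first almost global result for quasi-linear Schr\"odinger equations on $\T^d$ with $d\ge2$. The super-polynomial time appears to be new for $d=1$ as well. A version for general potentials is Theorem \ref{thm:main}.

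\subsection{Introduction to the instability theorem}
In Theorem \ref{thm:NLS} the datum is measured in a stronger norm than the solution. For $d\ge2$ one cannot use the same norm for both.

\begin{theorem}{\bf (Failure of Sobolev stability).}\label{thm:inst}
Let $d\ge2$ and $s_0=2d+12$. Let $V$ satisfy {\rm(H1)} and $V(0)\ne0$. There are $F$ satisfying {\rm(H2)} with $\sigma=7$, a sequence $\e_n\to0$ and times $T_n\le C\e_n^{-2}\log(1/\e_n)$ such that the following holds. Let $\|\cdot\|$ be any of the norms $\|\cdot\|_s$, $s\ge s_0$, or $\|\cdot\|_{\mathcal G^\vartheta}$. For every $n$ there is a trigonometric polynomial $u_0$ with $\|u_0\|\le2\e_n$ such that \eqref{NLS} has no solution $u\in C^0([0,T_n];H^{s_0})$ with datum $u_0$ and $\sup_t\|u(t)\|\le1$.
\end{theorem}

Some comments follow.
\begin{itemize}
\item For almost every $\vec m$ the two theorems apply to the same equation. The instability is therefore compatible with non-resonance at every order. This distinguishes it from the growth found in \cite{CGIS}, which comes from the resonant quartic terms of an equation without potential.
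\item Since our data are Gevrey, Theorem \ref{thm:NLS} does not contain the one dimensional Sobolev statement of \cite{FI}.
\item The nonlinearity of Theorem \ref{thm:inst} is a polynomial plus a term which is flat at $z=0$ and depends on $x$. We do not decide whether Sobolev stability fails for polynomial $F$, nor whether a Sobolev estimate with a finite loss of derivatives holds.
\end{itemize}

\subsection{Ideas of the proofs}
Let $T$ be the time to be reached. We treat three ranges of frequencies separately; see \cite{BFM,FMM} for related separations.

Up to a power of $\log(1/\e)$ we use a finite dimensional Birkhoff normal form, in the guise of formal integrals \cite{GG}. Above a threshold $\Lambda$, essentially a power of $T$, we only use energy estimates, which allow a growth $e^{CT}$. So the amplitude that reaches the frequency $\Lambda$ has to be smaller than $e^{-CT}$.

This is proved in the intermediate range, where we do not change variables. On each shell $|\xi|\sim\lambda$ we build an operator $\Phi(t)$ that almost commutes with the linearized equation, and we use $e^{\Phi}$ as an Agmon weight. The symbol of $\Phi$ is, at leading order, constant along resonant directions. This is a form of the geometric part of Nekhoroshev's theorem \cite{Po}. Quantum versions of that geometry were developed in \cite{Bou99,BLM,BL} for perturbations of order less than two. Here the perturbation has order two. Its smallness comes from $\e$, and the remainders are harmless because $\lambda\le\Lambda$.

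The instability occurs at far higher frequencies. Linearizing at a solution constant in $x$ gives a time periodic metric. A tiny thin wall, added to this metric, traps waves in a resonance and carries them along as the resonance moves. Two such transports, along different lattice directions, multiply the frequency by $1+c\e^2$. Capture into resonance is a classical phenomenon \cite{AKN}, and exponential acceleration by repeated capture is known for billiards \cite{GRT}.

\subsection{Plan of the paper}
Section \ref{sec:tools} collects the tools. Section \ref{sec:main} states the general stability theorem and deduces Theorem \ref{thm:NLS}. Section \ref{sec:barrier} contains the linear estimate on a shell, Section \ref{sec:proof} the proof of stability, and Section \ref{sec:inst} the proof of Theorem \ref{thm:inst}.

\section{Symbolic calculus and formal integrals}\label{sec:tools}

\noindent{\bf Notation.} $\Pi_{\le a}$, $\Pi_{>a}$, $\Pi_{[a,b]}$ are the Fourier projectors on the corresponding ranges of $|j|$. All cut-off functions are Gevrey of order $2$. We freely use that Gevrey classes are stable under products and composition.

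\subsection{Classes of symbols}
Fix parameters $\lambda,Q,\Delta_*\ge1$.

\begin{definition}
For $n\ge1$, $S_n$ is the space of families $b=(b_\ell(t,\xi))_{\ell\in\Z^d,|\ell|\le nQ}$ of $2\times2$ matrix functions on $\R\times\R^d$, with spectrum in $t$ contained in $[-nQ,nQ]$, such that
\[
|b|_n:=\sum_{\ell,\alpha}\frac1{\alpha!^\sigma}\Big(\frac{\lambda}{n\Delta_*}\Big)^{|\alpha|}\|\pa_\xi^\alpha b_\ell\|_{L^\infty}<\infty .
\]
We identify $b$ with its Weyl quantization
\begin{equation}\label{weyl}
\Op(b)\,e^{\ii j\cdot x}=\sum_\ell b_\ell(t,j+\ell/2)\,e^{\ii(j+\ell)\cdot x}.
\end{equation}
\end{definition}

\begin{lemma}{\bf (Calculus).}\label{lem:calc}
Let $b\in S_m$ and $c\in S_n$. The norm of $b$ on $L^2$ is at most $|b|_m$, and
\[
|bc|_{m+n}\le|b|_m|c|_n,\qquad|\pa_tb|_m\le mQ|b|_m,\qquad|\nabla_\xi b|_{m+1}\le Cm^{\sigma+1}\Delta_*\lambda^{-1}|b|_m .
\]
Multiplying each $b_\ell$ by a function $\mu_\ell(\xi)$ has norm at most $\sup_\ell|\mu_\ell|_1$ on $S_m$. If $b$ is scalar, then
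\begin{equation}\label{comm}
|[b,c]|_{m+n}\le C(m+n)^{\sigma+2}Q\Delta_*\lambda^{-1}|b|_m|c|_n .
\end{equation}
For arbitrary $b$, the matrix trace of $[b,c]$ satisfies \eqref{comm}.
\end{lemma}

\begin{proof}
We have $(bc)_\ell(\xi)=\sum_{\ell_1+\ell_2=\ell}b_{\ell_1}(\xi+\ell_2/2)c_{\ell_2}(\xi-\ell_1/2)$. The bounds on products follow from the Leibniz rule. The bound on $\pa_t$ is Bernstein's inequality. The bound on $\nabla_\xi$ follows from $\sup_k(k+1)^\sigma(\frac m{m+1})^k\le Cm^\sigma$. If $b$ is scalar, $bc$ and $cb$ differ only by the signs of the shifts, and \eqref{comm} follows from the mean value theorem. Finally ${\rm tr}[b,c]=\sum_{i,k}[b_{ik},c_{ki}]$.
\end{proof}

\subsection{Formal integrals}
The next lemma is a quantitative form of the classical construction by Lie series \cite{GG}. It will be used twice.

\begin{lemma}{\bf (Formal integrals).}\label{lem:formal}
In a Lie algebra, consider an element $\cD$, a subset $\fz$, and normed subspaces $\fg_n,\fh_n$ $(n\ge1)$ and $\fm_n$ $(n\ge0)$. Let $M,\beta\ge1$ and assume, for $m,n\le M$:
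\begin{itemize}
\item[(a)] the bracket maps $\fg_m\times\fh_n\to\fh_{m+n}$ and $\fg_m\times\fm_n\to\fm_{m+n}$ with norm at most $\beta$;
\item[(b)] each $p\in\fh_n$ equals $z+[\cD,\chi]$, with $z\in\fz\cap\fh_n$, $\chi\in\fg_n$ and $|z|+|\chi|\le\beta|p|$.
\end{itemize}
Let $P_n\in\fh_n$, $1\le n\le M$, satisfy $|P_n|\le\eta^n$. Let $I_0\in\fm_0$ commute with $\cD$ and with $\fz$. Then there are $I_n\in\fm_n$ with $|I_n|\le(30\beta^3\eta)^n|I_0|$ and
\begin{equation}\label{formal}
\Big[\cD+\sum_{k=1}^MP_k,\ \sum_{n=0}^MI_n\Big]=\sum_{k,n\le M,\ k+n>M}[P_k,I_n].
\end{equation}
For $n\geq1$, $I_n$ is a linear combination of brackets $\ad_{\chi_{n_1}}\cdots\ad_{\chi_{n_k}}I_0$ with $\chi_{n_i}\in\fg_{n_i}$ and $\sum n_i=n$.
\end{lemma}

\begin{proof}
Consider the formal series $\chi=\sum\tau^n\chi_n$ and $P=\sum\tau^nP_n$. The coefficient of $\tau^n$ in $e^{\ad_\chi}(\cD+P)$ is $p_n-[\cD,\chi_n]$, where $p_n$ is the coefficient of $\tau^n$ in
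\[
e^{\ad_\chi}P+\sum_{k\ge2}\frac1{k!}\ad_\chi^{k-1}[\chi,\cD].
\]
It belongs to $\fh_n$ and depends only on $\chi_1,\dots,\chi_{n-1}$. Define $\chi_n$ by applying (b) to $p_n$. Then $e^{\ad_\chi}(\cD+P)$ commutes with $I_0$ modulo $\tau^{M+1}$. Hence the coefficients $I_n$ of $e^{-\ad_\chi}I_0$ satisfy \eqref{formal}.

Let $\tau_0=(30\beta^3\eta)^{-1}$ and $x_n=\sum_{k\le n}|p_k|\tau_0^k$. Since $|\chi_k|\le\beta|p_k|$ and $|[\cD,\chi_k]|\le2\beta|p_k|$,
\[
x_n\le\frac{e^{\beta^2x_{n-1}}}{29\beta^3}+2\beta x_{n-1}\big(e^{\beta^2x_{n-1}}-1\big).
\]
By induction $x_n\le(10\beta^3)^{-1}$. Therefore $\sum_{1\le n\le M}|I_n|\tau_0^n\le(e^{1/10}-1)|I_0|$.
\end{proof}

\subsection{Geometry of resonances}

\begin{lemma}\label{lem:geom}
Let $n\ge1$ and $\gamma'=\frac1{20}(3n^d)^{-d}$. There is a $1$-Lipschitz function $G$ on $\R^d$, with $|\xi|\le G(\xi)\le|\xi|+\frac1{20}$, having the following property. If $\ell\in\Z^d$ and $0<|\ell|\le n$, then on the slab $|\ell\cdot\xi|\le\gamma'$ the function $G$ is constant along lines parallel to $\ell$.
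\end{lemma}

\begin{proof}
Set $b_0=0$ and $b_k=\gamma'(3n^d)^k$ for $1\le k\le d$. Define
\[
G(\xi)=\max_{\mathcal M}\big(|P_{\mathcal M}^\perp\xi|^2+b_{\dim\mathcal M}^2\big)^{1/2}.
\]
Here $\mathcal M$ runs over the subspaces, including $\{0\}$, spanned by integer vectors of length at most $n$, and $P_{\mathcal M}$ is the orthogonal projection. It suffices to prove that on the slab every maximizer $\mathcal M$ contains $\ell$.

Suppose not, and let $k=\dim\mathcal M$. Comparison with $\{0\}$ gives $|P_{\mathcal M}\xi|\le b_k$. The vector $\ell'=P_{\mathcal M}^\perp\ell$ has length at least $n^{-k}$, because Gram determinants of independent integer vectors are at least $1$. Thus
\[
|\ell'\cdot\xi|/|\ell'|\le n^k(\gamma'+nb_k)\le\tfrac23b_{k+1}.
\]
Replacing $\mathcal M$ by $\mathcal M+\R\ell$ increases the expression under the square root by at least $b_{k+1}^2-b_k^2-\frac49b_{k+1}^2>0$. This is a contradiction.
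\end{proof}

\subsection{Energy estimates}

\begin{lemma}\label{lem:en}
Let $\Pi$ be a Fourier projector. Let $v$ and $w=\Pi w$ belong to $C^0H^{d+4}\cap C^1H^{d+2}$, with $v$ small enough in $W^{1,\infty}$ and $\|\pa_tv\|_{W^{1,\infty}}\le1$. Suppose $\ii\pa_tw=\Pi(\Omega w+\mathcal B)+g$, where either $\mathcal B=d\cN(v)w$, or $\mathcal B=\cN(v+w)-\cN(v)$ and $w$ is small enough in $W^{1,\infty}$. Then, uniformly in $\Pi$,
\[
\|w(t)\|_1\le C\|w(0)\|_1+C\int_0^t(\|w\|_1+\|g\|_1)\,dt'.
\]
\end{lemma}

\begin{proof}
The equation with $g=0$ is generated, on the range of $\Pi$, by the Hamiltonian $\mathcal K(t,w)=\int\Omega w\,\bar w+F_2\,dx$. In the two cases $F_2$ is respectively $\frac12F''(x,Jv)[Jw,Jw]$ and $F(x,Jv+Jw)-F(x,Jv)-F'(x,Jv)Jw$. Hence
\[
\frac d{dt}\mathcal K=\pa_t\mathcal K+d_w\mathcal K[-\ii g]=O\big(\|w\|_1^2+\|w\|_1\|g\|_1\big).
\]
The derivative of $\|w\|_0^2$ obeys the same bound. Finally $\mathcal K+C\|w\|_0^2$ is equivalent to $\|w\|_1^2$, because $F''(x,0)=0$.
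\end{proof}

We shall work with the Galerkin approximations
\begin{equation}\label{gal}
\ii\pa_tu=\Pi_{\le n}(\Omega u+\cN(u)),\qquad u(0)=\Pi_{\le n}u_0 .
\end{equation}
Their high norms are estimated through time derivatives, as in \cite{PTV}.

\begin{lemma}\label{lem:high}
Let $k\ge d+3$. As long as the solution of \eqref{gal} is small enough in $H^{2k}$, one has $\|u(t)\|_{2k+1}\le Ce^{Ct}(1+\|u_0\|_{2k+1})$, uniformly in $n$.
\end{lemma}

\begin{proof}
We claim that, for $j\le k$ and $m\in\{2k,2k+1\}$,
\begin{equation}\label{timeder}
\|\pa_t^ju-(-\ii\Omega)^ju\|_{m-2j}\le C\|u\|_{2k}\|u\|_m .
\end{equation}
For $j=1$ this is Moser's estimate. For $j\geq1$, $\pa_t^j\cN(u)$ is a sum of terms
\[
\pa_a^*\,F^{(p+1)}(x,Ju)[J\pa_t^{j_1}u,\dots,J\pa_t^{j_p}u],\qquad j_i\ge1,\quad\textstyle\sum j_i=j .
\]
If $j<k$, estimate a factor with largest $j_i$ in $H^{m-2j-1}$. The other factors have $j_i\le j/2$. By induction they, and the coefficient, are bounded in $H^{2k-1-j}$, which acts by multiplication on $H^{m-2j-1}$. Each term is at least quadratic in $u$, so \eqref{timeder} follows for $j+1$.

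For $j=k$ and $p\ge2$, estimate the largest factor in $H^2$ and the others in $H^{k-1}$. This shows that $w=\pa_t^ku$ solves the linear equation of Lemma \ref{lem:en}, with $v=u$ and $\|g\|_1\le C\|u\|_{2k+1}$. By \eqref{timeder}, $\|w\|_1+1$ is equivalent to $\|u\|_{2k+1}+1$. We conclude by Gronwall's lemma.
\end{proof}

\section{Main result and applications}\label{sec:main}

Let $\omega_j=|j|^2+V(j)$.

\begin{definition}{\bf (Small divisors).}
A tuple $(\varsigma_i,j_i)_{i\le p}$ in $\{\pm1\}\times\Z^d$ is \emph{paired} if $\sum_{i:|j_i|^2=n}\varsigma_i=0$ for every $n$. We denote by $\mathfrak d(r,R)$ the minimum of $|\sum\varsigma_i\omega_{j_i}|$ over the non-paired tuples with $p\le r$ and $|j_i|\le R$.
\end{definition}

\begin{theorem}{\bf (Stability).}\label{thm:main}
Assume {\rm(H1)}, {\rm(H2)} and let $\vartheta\in(0,1]$. There are $A_0,c_0>0$ such that for any $s\ge2d+6$ there are $\e_0,C_s>0$ with the following property. Let $\e\le\e_0$ and $L=\log(1/\e)$. Let $r$ be an integer with
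\begin{equation}\label{NR}
20\le r\le L,\qquad\mathfrak d(r+2,L^{A_0})\ge\e^{1/10}.
\end{equation}
If $\|u_0\|_{\mathcal G^\vartheta}\le\e$, then \eqref{NLS} has a unique solution, continuous in $H^s$, for $|t|\le\e^{-c_0r}$. It satisfies $\|u(t)\|_s\le C_s\e$.
\end{theorem}

In particular, a non-resonance condition of the type used in \cite{FI}, namely $\mathfrak d(r,R)\ge c_rR^{-N_r}$ for every $r$, gives the time $\e^{-N}$ for every $N$.

\begin{proof}[{\bf Proof of Theorem \ref{thm:NLS}}]
The function \eqref{pot} is holomorphic and bounded in a region $|{\rm Im}\,\xi|\le c\langle{\rm Re}\,\xi\rangle$, so (H1) holds.

Fix integers $r,R\ge1$. There are at most $(5R^2)^r$ distinct non-paired divisors. Each is an affine function of $\vec m$, in which $m_k$ has coefficient $2^{-k}\sum_{i=1}^pc_it_i^{k+1/2}$. Here $1\le p\le r$, the $c_i$ are non-zero integers, and the $t_i=\langle j_i\rangle^{-2}$ are distinct. Note that $t_i\ge(2R^2)^{-1}$ and $|t_i-t_{i'}|\ge(2R^2)^{-2}$.

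The polynomial $q(t)=\prod_{i\ge2}(t-t_i)$ has coefficients of total size at most $2^p$, and
\[
\Big|\sum_ic_it_i^{3/2}q(t_i)\Big|=|c_1t_1^{3/2}q(t_1)|\ge(2R^2)^{-2p}.
\]
So some $m_k$ with $k\le p$ has a coefficient of modulus at least $(2R)^{-4r}$. It follows that $\mathfrak d(r,R)<\gamma_0(3R)^{-8r}$ with probability at most $2\gamma_0(3R)^{-2r}$, which is summable in $r$ and $R$.

Thus for almost every $\vec m$ there is $\gamma_0>0$ with $\mathfrak d(r,R)\ge\gamma_0(3R)^{-8r}$ for all $r,R$. Then \eqref{NR} holds with $r=\lfloor c'L/\log L\rfloor$ and $c'$ small.
\end{proof}

\section{A barrier estimate for linear equations}\label{sec:barrier}

Given matrices of functions $a=(\mathsf A_{bb'},\mathsf B_{bb'})_{0\le b,b'\le d}$, set
\[
\mathcal L[a]w=\sum_{b,b'}\pa_b^*\big(\mathsf A_{bb'}\pa_{b'}w+\mathsf B_{bb'}\pa_{b'}\bar w\big).
\]
We call $a$ \emph{Hamiltonian} if $\mathsf A$ is Hermitian and $\mathsf B$ is symmetric. Thus $d\cN(u)=\mathcal L[F''(x,Ju)]$, where $F''=(F_{\bar zz},F_{\bar z\bar z})$ is Hamiltonian. We shall use the algebra norms
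\[
|g|_{\lambda,\Theta}=\sum_\ell(1+|\ell|)^2e^{\Theta\min(|\ell|/\lambda,2)}|g_\ell| .
\]

\begin{proposition}{\bf (Barrier).}\label{prop:barrier}
There are $A,C_1,Q_0,C\ge2$, depending on $d,\sigma,V$, such that the following holds. Let $Q\ge Q_0$ be an integer, and let $\Theta,T\ge1$ and $\lambda$ satisfy
\begin{equation}\label{range}
\lambda\ge(Q\Theta)^A,\qquad\lambda^4T\le e^Q .
\end{equation}
On an interval $[0,T']\subset[0,T]$ let $a=a^0+a^1$, where:
\begin{itemize}
\item[(i)] $a^0$ is Hamiltonian, is defined for all $t\in\R$, has frequencies at most $Q$ in $t$ and in $x$, and $\|a^0\|_{L^\infty}\le Q^{-A}$;
\item[(ii)] $\sup_t|a^1(t)|_{\lambda,C_1\Theta}\le\lambda^{-2}T^{-1}$.
\end{itemize}
If $w\in C^1([0,T'];H^1)$ and $\Pi_{[4\lambda,7\lambda]}(\ii\pa_tw-\Omega w-\mathcal L[a]w)=g$, then
\[
\sup_t\|\Pi_{[5\lambda,6\lambda]}w\|_0\le CT\Big(e^{-\Theta}\sup_t\|w\|_1+e^{\Theta}\|w(0)\|_0+e^\Theta\sup_t\|g\|_0\Big).
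\]
\end{proposition}

The rest of this section proves the proposition. We use the classes $S_n$ with
\[
\gamma=\tfrac1{80}(3Q^{2d})^{-d},\qquad\Delta_*=Q^3/\gamma .
\]
The constants and exponents denoted by $C$ do not depend on $A$, which is chosen large at the end. We write $\Pi'=\Pi_{[4\lambda,7\lambda]}$.

\subsection{Localization}
Let $W=(w,\bar w)$ and $E={\rm diag}(1,-1)$. Let $\mathsf S[a]$ be the matrix operator such that $\mathsf S[a]W=(\mathcal L[a]w,\overline{\mathcal L[a]w})$. The operator $\mathsf S[a^0]$ is self-adjoint; let $\mathsf s$ be its Weyl symbol.

Take a cut-off $0\le\zeta\le1$, equal to $1$ for $3\lambda\le|\xi|\le8\lambda$ and supported in $2\lambda\le|\xi|\le9\lambda$. Set
\[
h_0=\zeta|\xi|^2+(1-\zeta)\lambda^2,\qquad\cH=E\,\Op\big(h_0+\zeta(V+\mathsf s)\big).
\]
Then $E\cH$ is self-adjoint, and
\begin{equation}\label{eqW}
\Pi'(\pa_t+\ii\cH)W=-\ii E\big(\Pi'\mathsf S[a^1]W+(g,\bar g)\big).
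\end{equation}
Write $\pa_t+\ii\cH=\cD+P$, with $\cD=\pa_t+\ii h_0E$.

Split a symbol into scalar and traceless parts, $b=b^{\rm sc}+b^{\rm tl}$. Let $\fg_n$ and $\fh_n$ be the space $S_n$ with the norms
\[
|b|_{\fg_n}=\lambda^{-1}|b^{\rm sc}|_n+|b^{\rm tl}|_n,\qquad|b|_{\fh_n}=\lambda^{-1}|b^{\rm sc}|_n+\lambda^{-2}|b^{\rm tl}|_n .
\]
By Lemma \ref{lem:calc}, a bracket with a scalar symbol gains $Q^C/\lambda$, and so does the scalar part of any bracket. Also, the bracket of a scalar symbol with a traceless one is traceless. Hence the brackets $\fg_m\times\fg_n\to\fg_{m+n}$ and $\fg_m\times\fh_n\to\fh_{m+n}$ have norm at most $Q^C$ for $m,n\le Q+1$.

The trace of $E\mathsf s$ involves only the antisymmetric matrix $\mathsf A-\bar{\mathsf A}$, so it has degree one in $\xi$. Therefore
\begin{equation}\label{Psmall}
|P|_{\fh_1}\le\eta:=CQ^{d+1-A}.
\end{equation}

\subsection{The homological equation}
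Let $\kappa_\ell(\xi)=\zeta_1(\xi/\lambda)\,\zeta_2(\ell\cdot\xi/(\gamma\lambda))$. The cut-off $\zeta_1$ equals $1$ for $4\le|\xi|\le7$ and is supported in $3.5\le|\xi|\le7.5$. The cut-off $\zeta_2$ vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. Let $\fz$ be the set of diagonal symbols $z\in S_Q$ such that $z_\ell(t,\xi)=0$ whenever $\kappa_\ell(\xi)=1$.

We check condition (b) of Lemma \ref{lem:formal} with $M=Q$. One has
\[
[\cD,\chi]_\ell=(\pa_t+\ii\delta_\ell E)\chi_\ell,\qquad\delta_\ell=h_0(\xi+\ell/2)\mp h_0(\xi-\ell/2),
\]
with the minus sign if $\chi$ is diagonal and the plus sign if it is off-diagonal. We treat these two parts of $p\in\fh_n$ separately.

In the diagonal case $\delta_\ell=2\ell\cdot\xi$ on the support of $\kappa_\ell$. We set $\mu_\ell=\kappa_\ell/\delta_\ell$, so that $|\mu_\ell|_1\le C/(\gamma\lambda)$. In the off-diagonal case we set $\mu_\ell=1/\delta_\ell$, so that $|\mu_\ell|_1\le C\lambda^{-2}$. In both cases $\mu\pa_t$ has norm at most $CQ^2/(\gamma\lambda)\le1/2$ on $S_n$. Define
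\[
q=\sum_{k\ge0}(\ii E\mu\pa_t)^kp,\qquad\chi=-\ii E\mu q,\qquad z=(1-\mu\delta)q .
\]
Then $p=z+[\cD,\chi]$ and $z\in\fz$. Moreover $|q-p|_n\le Q^C\lambda^{-1}|p|_n$, which gives $|q|_{\fh_n}\le Q^C|p|_{\fh_n}$. Multiplication by $E$ exchanges the scalar and traceless parts of a diagonal symbol, and preserves off-diagonal symbols. Hence $|\chi|_{\fg_n}+|z|_{\fh_n}\le Q^C|p|_{\fh_n}$.

So Lemma \ref{lem:formal} applies with $\beta=Q^C$ and $P_1=P$. By \eqref{Psmall}, for $A$ large,
\begin{equation}\label{rho}
\varrho:=30\beta^3\eta\le Q^{-\sigma-2}\Delta_*^{-1}.
\end{equation}

\subsection{Two almost conserved operators}
Let $G$ be given by Lemma \ref{lem:geom} with $n=Q^2$, so that $\gamma'=4\gamma$. Let $0\le\psi\le1$ be a cut-off equal to $1$ on $[4.5,6.5]$ and supported in $[4.3,6.7]$. Let $\rho$ be a non-negative Gevrey mollifier, rescaled to the ball of radius $\gamma Q^{-2}$. Define the scalar symbol
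\[
\Phi_0(\xi)=\Theta\,\big((\psi\circ G)*\rho\big)(\xi/\lambda).
\]
It equals $\Theta$ for $4.6\le|\xi|/\lambda\le6.4$ and is supported in $4.2\le|\xi|/\lambda\le6.8$. As $\psi\circ G$ is Lipschitz and $Q$ is large,
\[
|\Phi_0|_1\le\tfrac32\Theta,\qquad|\nabla\Phi_0|_1\le C\Theta/\lambda .
\]

The symbol $\Phi_0$ commutes with $\cD$. It also commutes with $\fz$, because $\Phi_0(\xi+\ell/2)=\Phi_0(\xi-\ell/2)$ when $|\ell|\le Q^2$ and $\kappa_\ell(\xi)\ne1$. Indeed, either $|\xi|\notin[4\lambda,7\lambda]$ and both values vanish, or $|\ell\cdot\xi|\le2\gamma\lambda$. In the second case both convolutions involve only points of the slab of Lemma \ref{lem:geom}. The matrix $E$ commutes with $\cD$ and $\fz$ too.

Apply Lemma \ref{lem:formal} to $I_0=\Phi_0$ with $\fm_n=\fg_{n+1}$, and to $I_0=E$ with $\fm_n=\fh_{n+1}$. We obtain $\Phi,\mathcal E\in S_{Q+1}$ such that
\begin{equation}\label{Phi}
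|\Phi|_{Q+1}\le2\Theta,\qquad|\Phi^{\rm tl}|_{Q+1}+|\nabla_\xi\Phi|_{Q+2}\le C\Theta/\lambda,\qquad|\mathcal E-E|_{Q+1}\le1/2 .
\end{equation}
For the gradient we used $|\Phi-\Phi_0|_{Q+1}\le4\varrho\Theta$, Lemma \ref{lem:calc} and \eqref{rho}. By \eqref{formal} and \eqref{range},
\begin{equation}\label{almost}
|[\pa_t+\ii\cH,\Phi]|_{Q+2}+|[\pa_t+\ii\cH,\mathcal E]|_{Q+2}\le C\lambda^2\Theta\varrho^Q\le T^{-1}.
\end{equation}

The brackets that make up $\Phi-\Phi_0$ move frequencies by at most $Q^2\le\lambda/10$. So their $j$-th row and column vanish if $\Phi_0$ is constant on the ball of radius $Q^2$ around $j$. Consequently
\begin{equation}\label{local}
\Phi=\Pi'\Phi\Pi',\qquad\Pi_{[5\lambda,6\lambda]}\Phi=\Theta\,\Pi_{[5\lambda,6\lambda]} .
\end{equation}

\begin{lemma}{\bf (Conjugation).}\label{lem:conj}
For $|\tau|\le1$, $b\in S_n$ with $n\le2Q$, and $k\in\Z^d$, one has in operator norm
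\[
\|e^{\tau\Phi}be^{-\tau\Phi}\|\le3|b|_n,\qquad\|e^\Phi e^{\ii k\cdot x}e^{-\Phi}\|\le e^{C_1\Theta|k|/\lambda}.
\]
\end{lemma}

\begin{proof}
Let $l_0=\lceil4\Theta\rceil$. By \eqref{comm} and \eqref{Phi}, each of the first $l_0$ commutators with $\Phi$ multiplies the norm by at most $(Q\Theta)^C/\lambda\le e^{-1}$. Taylor's formula in $\tau$ at order $l_0$, with $\|e^{\pm\tau\Phi}\|\le e^{2\Theta}$, bounds the first quantity by $(\sum_{l<l_0}e^{-l}+e^{4\Theta-l_0})|b|_n\le3|b|_n$.

The operator $U(\tau)=e^{\tau\Phi}e^{\ii k\cdot x}e^{-\tau\Phi}$ solves $U'=e^{\tau\Phi}b\,e^{-\tau\Phi}U$, where $b$ has symbol $\Phi(\xi)-\Phi(\xi-k)$. By \eqref{Phi}, $|b|_{Q+2}\le C\Theta|k|/\lambda$. The first estimate and Gronwall's lemma give the second one.
\end{proof}

\subsection{The weighted estimate}
Set $Y=(e^\Phi-1)W$. Then $(\pa_t+\ii\cH)Y=\mathsf f$, where
\[
\mathsf f=\int_0^1e^{\tau\Phi}[\pa_t+\ii\cH,\Phi]e^{-\tau\Phi}d\tau\,(Y+W)+(e^\Phi-1)\Pi'(\pa_t+\ii\cH)W .
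\]
The first term is estimated by \eqref{almost} and Lemma \ref{lem:conj}. For the second we use \eqref{eqW} and expand $a^1$ in Fourier series.

In a mode $|k|\le\lambda$, the presence of $\Pi'$ allows us to replace each $\pa_b$ by $\zeta(D)\pa_b\in S_1$. By Lemma \ref{lem:conj} this mode contributes at most $C\lambda^2e^{C_1\Theta|k|/\lambda}|a^1_k|(\|Y\|_0+\|W\|_0)$. A mode $|k|>\lambda$ contributes at most $C\lambda e^{2\Theta}|a^1_k|\|W\|_1$. By (ii),
\[
\|\mathsf f\|_0\le CT^{-1}(\|Y\|_0+\|W\|_1)+Ce^{2\Theta}\|g\|_0 .
\]

By \eqref{Phi}, the quantity ${\rm Re}(E\mathcal EY,Y)_{L^2}$ is equivalent to $\|Y\|_0^2$. Since $E\cH$ is self-adjoint, \eqref{almost} bounds its time derivative by $C\|Y\|_0(T^{-1}\|Y\|_0+\|\mathsf f\|_0)$. Gronwall's lemma yields
\[
\|Y(t)\|_0\le CT\Big(\sup_t\|W\|_1+e^{2\Theta}\|W(0)\|_0+e^{2\Theta}\sup_t\|g\|_0\Big).
\]
By \eqref{local}, $\Pi_{[5\lambda,6\lambda]}Y=(e^\Theta-1)\Pi_{[5\lambda,6\lambda]}W$. This proves Proposition \ref{prop:barrier}. \qed

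\section{Proof of the stability theorem}\label{sec:proof}

\subsection{Parameters and bootstrap assumptions}
Let $A,C_1$ be as in Proposition \ref{prop:barrier}, and $c_1=1/(4C_1)\le1/8$. Fix $\theta>0$ with
\[
\theta\le\min(\vartheta,1/(2\sigma),1/A),\qquad10^\theta\le1+c_1/8 .
\]
With $c>0$ to be chosen, define
\begin{gather*}
\Gamma=rL/20,\qquad K=\Gamma^{1/\theta},\qquad Q=\lceil K^{\sigma+5}\rceil,\qquad R=(KQ)^A,\qquad R'=10^{1/\theta}R,\\
T=e^{c\Gamma},\qquad\Lambda=RT^{2/\theta},\qquad f(\lambda)=\Gamma\max(1,\lambda/R)^\theta,\qquad\varpi(j)=\min(|j|^\theta,2\Gamma).
\end{gather*}
Since $L\le\Gamma\le L^2$, we have $R'\le L^{A_0}$ for a suitable $A_0$. We shall prove the theorem with $c_0=c/20$. Note that $\varpi$ is subadditive and that
\[
f(R')=10\Gamma,\qquad f(\Lambda)=\Gamma T^2,\qquad\lambda^\theta\ge\Gamma f(\lambda)\ \text{ for }\lambda\ge R .
\]

We write $X\lessapprox Y$ if $X\le\Lambda^CY$ for small $\e$, with $C$ independent of $c$ and $s$. This absorbs constants, powers of $L$, and $T$. Only finitely many exponents $C$ occur. We choose $c$ last, so that all the corresponding $\Lambda^C$ are at most $e^{c_1\Gamma/100}$. Throughout, $\e$ is small enough.

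It suffices to treat $t\ge0$ and $s=2k$, $k\ge d+3$. Let $u$ solve \eqref{gal} with $n\ge2\Lambda$. Suppose that on $[0,T']\subset[0,T]$
\begin{gather}
\|e^{\varpi(D)}\Pi_{\le R'}u\|_0\le2\e,\tag{B1}\\
|u_j|\le e^{-f(|j|)}\ \text{ for }10R\le|j|\le\Lambda,\qquad\|\Pi_{>\Lambda}u\|_1\le e^{-f(\Lambda)},\tag{B2}\\
\|u\|_s\le\e^{1/2}.\tag{B3}
\end{gather}
These inequalities are strict at $t=0$. We shall show that they are strict on $[0,T']$. Since $f(|j|)\le\varpi(j)$ for $K<|j|\le10R$, they imply
\begin{equation}\label{tails}
|u_j|\le e^{-f(|j|)}\quad(K<|j|\le\Lambda),\qquad\|\Pi_{>\lambda}u\|_1\lessapprox e^{-f(\lambda)}\quad(K\le\lambda\le\Lambda).
\end{equation}
The datum satisfies $\|\Pi_{>\lambda}u_0\|_1\le e^{-2f(\lambda)}$ for $\lambda\ge R$.

\subsection{Birkhoff normal form on the low modes}
Let $\cN_r$ be the nonlinearity associated with the Taylor polynomial in $(z,\bar z)$ of $F$ of degree $r+2$. Let $\lambda\in\{K,R'\}$ and $y=\Pi_{\le\lambda}u$. By (H2) and (B1), the Taylor remainder of $\cN(y)$ has $H^{-1}$ norm at most $(L^C\e)^{r+2}\le e^{-10\Gamma}$. By \eqref{tails},
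\begin{equation}\label{lowODE}
\ii\pa_ty=\Pi_{\le\lambda}(\Omega y+\cN_r(y))+\mathsf r,\qquad\|\mathsf r\|_0\lessapprox e^{-f(\lambda)} .
\end{equation}

Take $\lambda=R'$. We apply Lemma \ref{lem:formal}, with $M=r$, to the Poisson algebra of polynomials in $(u_j,\bar u_j)_{|j|\le R'}$. Here $\cD=\sum\omega_j|u_j|^2$, and $\fz$ is the span of the paired monomials. The spaces $\fg_m=\fh_m$ and $\fm_m$ consist of the homogeneous polynomials of degree $m+2$, with weighted $\ell^1$ norms on the coefficients. The weight of a monomial with indices $(\varsigma_i,j_i)$ is
\[
e^{\varpi(\sum\varsigma_ij_i)}\ \text{ in }\fg_m,\qquad e^{-\sum\varpi(j_i)}\ \text{ in }\fm_m .
\]
By subadditivity of $\varpi$, the brackets in (a) have norm at most $(r+2)^2$. For $\fm_m$ one uses $\varpi(j_1)\le\varpi(\sum\varsigma_ij_i)+\sum_{i\ge2}\varpi(j_i)$, where $j_1$ is the contracted index. Thanks to \eqref{NR}, conditions (a) and (b) hold with $\beta=2\e^{-1/10}$.

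Let $P_m$ be the term of degree $m+2$ of $\int F(x,Jy)dx$. The Fourier coefficients of $\pa_{z,\bar z}^\alpha F(\cdot,0)$ are bounded by $C^{|\alpha|+1}\alpha!^\sigma e^{-|\ell|^{1/\sigma}/C}$, and $\theta<1/\sigma$. Hence $|P_m|\le\eta^m$ with $\eta=L^C$, and $2\e\cdot30\beta^3\eta\le\e^{1/2}$.

The polynomial $I_0=\sum e^{2\varpi(j)}|u_j|^2$ commutes with $\cD$ and $\fz$, and $|I_0|\le L^C$. Let $I=\sum_{m\le r}I_m$. From (B1), \eqref{formal} and \eqref{lowODE} we get
\[
|I(y)-I_0(y)|\le L^C\e^{5/2},\qquad\Big|\frac d{dt}I(y)\Big|\lessapprox\e^{2+r/2}+\e\,e^{2\Gamma}e^{-10\Gamma}\le2\e^2e^{-7\Gamma}.
\]
Therefore $I_0(y)\le2\e^2$ on $[0,T']$, which improves (B1).

\subsection{The coefficients of the linearized equation}

\begin{lemma}{\bf (Composition).}\label{lem:nem}
Let $\mathsf G$ be a derivative of $F$ in $(z,\bar z)$ of order one or two. Let $R\le\lambda\le\Lambda$ and $1\le\Theta\le2f(\lambda)$. Let $Y,Z$ be trigonometric polynomials of degrees at most $K$ and $\Lambda$, with $\|Y\|_{L^\infty}\le1/2$ and $|Z|_{\lambda,\Theta}\le\delta\le e^{-c_1\Gamma/8}$. Then
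\[
|\mathsf G(x,Y)|_{\lambda,\Theta}\lessapprox1,\qquad|\mathsf G(x,Y+Z)-\mathsf G(x,Y)|_{\lambda,\Theta}\lessapprox\delta .
\]
\end{lemma}

\begin{proof}
Since $R\geq KQ$, the exponent of the weight satisfies
\begin{equation}\label{weight}
\Theta\min(|\ell|/\lambda,2)\le4\Gamma(|\ell|/R)^\theta\le4(|\ell|/Q)^\theta .
\end{equation}
The function $(\pa_{z,\bar z}^\alpha\mathsf G)(x,Y)$ is Gevrey at scale $1/K$, with Fourier coefficients bounded by $C^{|\alpha|+1}\alpha!^\sigma e^{-(|\ell|/K)^{1/\sigma}/C}$. By \eqref{weight} its norm is $\lessapprox C^{|\alpha|}\alpha!^\sigma$.

Expand in $Z$ to order $l=\lceil2\Theta\rceil+2\lessapprox1$. We have $Cl^\sigma\delta\le\delta^{1/2}\le e^{-1}$. So the terms of orders $1,\dots,l-1$ have total norm $\lessapprox\delta$. By Bernstein's inequality the remainder has $C^{d+3}$ norm $\lessapprox(Cl^\sigma\delta)^l\le\delta e^{-2\Theta}$. This compensates for the exponential weight, which is at most $e^{2\Theta}$.
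\end{proof}

We now replace $y=\Pi_{\le K}u$ by a function which is Gevrey in time. The vector field of \eqref{lowODE}, with $\lambda=K$ and $\mathsf r=0$, is a polynomial in $(y,\bar y)$. It is bounded by $CK^2\e$ on the polydisc of radius $4\e$. So its solution through $y(t_0)$ is holomorphic for $|t-t_0|\le K^{-3}$ and stays in the polydisc of radius $3\e$. For real times in this disc and in $[0,T']$, it differs from $y$ by $\lessapprox e^{-\Gamma}$.

Glue these local solutions with a partition of unity at scale $K^{-4}$. We obtain $\tilde y(t)$, defined on $\R$ and of degree at most $K$ in $x$, with
\[
\|\tilde y-y\|_0\lessapprox e^{-\Gamma}\ \text{ on }[0,T'],\qquad|\pa_t^l\tilde y_j|\le C\e(CK^4)^ll!^\sigma .
\]
Then $b=F''(x,J\tilde y)$ satisfies $|b|\le L^C\e$ and $|\pa_{t,x}^\alpha b|\le C(CK^4)^{|\alpha|}\alpha!^\sigma$.

Define $a^0=\rho_0(D_t/Q)\rho_0(|D_x|/Q)b$, where $\rho_0$ is a real even cut-off, supported in $(-1,1)$ and equal to $1$ near $0$. It satisfies (i) of Proposition \ref{prop:barrier}. Bernstein's inequality on dyadic blocks, with $l=\lceil\Gamma\rceil$ derivatives, gives
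\[
\|b-a^0\|_{L^\infty}\le C(CK^4l^\sigma/Q)^l\le e^{-\Gamma}.
\]
For $|\ell|>Q$ we use the bound $|b_\ell|\le Ce^{-(|\ell|/K)^{1/\sigma}/C}$. With \eqref{weight} we obtain, for $\lambda,\Theta$ as in Lemma \ref{lem:nem},
\begin{equation}\label{ba0}
|b-a^0|_{\lambda,\Theta}\lessapprox e^{-\Gamma}.
\end{equation}

\subsection{The intermediate modes}
Let $2R\le\lambda\le\Lambda/5$, and set
\[
v=\Pi_{\le\lambda}u,\qquad w=\Pi_{>\lambda}u,\qquad\Theta'=\tfrac34f(\lambda),\qquad\Theta=c_1f(\lambda).
\]
For $|j|\le\lambda$ one has $f(\lambda)|j|/\lambda\le f(|j|)$. By \eqref{tails}, $Z=J(v-\tilde y)$ therefore satisfies $|Z|_{\lambda,\Theta'}\lessapprox e^{-\Gamma/4}$. Lemma \ref{lem:nem} with $Y=J\tilde y$, and \eqref{ba0}, give
\[
|F'(x,Jv)|_{\lambda,\Theta'}\lessapprox1,\qquad|F''(x,Jv)-a^0|_{\lambda,\Theta'}\lessapprox e^{-\Gamma/4}.
\]
As $C_1\Theta\le\Theta'$, the second bound shows that $a=F''(x,Jv)$ satisfies (ii) of Proposition \ref{prop:barrier}. Condition \eqref{range} holds too, since $(Q\Theta)^A\le(Q\Gamma)^A\lambda/R\le\lambda$ and $\Lambda^4T\le e^\Gamma$.

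The function $w$ solves the equation of that proposition with
\[
g=\Pi_{[4\lambda,7\lambda]}\Big(\cN(v)+\big[\cN(v+w)-\cN(v)-d\cN(v)w\big]\Big).
\]
The bound on $F'(x,Jv)$ shows that the first term is $\lessapprox e^{-2\Theta'}$ in $L^2$. The second is $\lessapprox\|w\|_{W^{1,\infty}}\|w\|_1\le C\|w\|_1^{3/2}$, by interpolation with (B3). Thus $\|g\|_0\lessapprox e^{-\frac32f(\lambda)}$, and Proposition \ref{prop:barrier} yields
\[
\|\Pi_{[5\lambda,6\lambda]}u\|_0\lessapprox e^{-(1+c_1)f(\lambda)}.
\]
Choose $\lambda=|j|/5$. Since $5^\theta(1+c_1/2)\le1+3c_1/4$, we get
\begin{equation}\label{improved}
|u_j|\le e^{-(1+c_1/2)f(|j|)},\qquad10R\le|j|\le\Lambda .
\end{equation}
This improves the first part of (B2).

\subsection{The high modes}
Now let $v=\Pi_{\le\Lambda}u$, $w=\Pi_{>\Lambda}u$ and $\Theta'=(1+c_1/4)f(\Lambda)$. For $|j|\le10R$ one has $\Theta'|j|/\Lambda\le1$. So \eqref{tails} and \eqref{improved} give $|J(v-\tilde y)|_{\Lambda,\Theta'}\lessapprox e^{-c_1\Gamma/4}$. By Lemma \ref{lem:nem}, $\|\Pi_{>\Lambda}\cN(v)\|_1\lessapprox e^{-\Theta'}$.

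Apply Lemma \ref{lem:en} with $\Pi=\Pi_{>\Lambda}\Pi_{\le n}$ and $g=\Pi\cN(v)$. It gives
\[
\|w\|_1\lessapprox e^{CT}e^{-(1+c_1/4)f(\Lambda)}.
\]
Since $f(\Lambda)=\Gamma T^2$, this improves the second part of (B2).

It remains to improve (B3). Lemma \ref{lem:high} gives $\|u\|_{s+1}\le Ce^{CT}$. By interpolation,
\[
\|\Pi_{>\Lambda}u\|_s\le Ce^{CT}e^{-\Gamma T^2/s}\le\e .
\]
By (B2), $\|\Pi_{[R',\Lambda]}u\|_s\le\e$, because $f\ge10\Gamma$ in this range and $R'\le L^{A_0}$. By (B1), $\|\Pi_{\le R'}u\|_s\le C_s\e$. Hence $\|u\|_s\le C_s\e<\e^{1/2}$.

The bootstrap is closed. The Galerkin solutions thus exist on $[0,T]$, satisfy $\|u\|_s\le C_s\e$, and are bounded in $C^0H^{s+1}\cap C^1H^{s-1}$ uniformly in $n$. A subsequence converges in $C^0H^s$ to a solution of \eqref{NLS}. Uniqueness follows from Lemma \ref{lem:en} with $\Pi={\rm Id}$ and a continuity argument. This proves Theorem \ref{thm:main}. \qed

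\section{Instability in dimension two and higher}\label{sec:inst}

We prove Theorem \ref{thm:inst}. Let $q=4^n$, with $n$ large, and $\e=\e_n=10/q$; we then relabel the sequence. We look for $F$ in the form
\begin{equation}\label{Fex}
F=|z_2-({\rm Re}\,z_0)z_1|^2-|z_2|^2+\sum_n\sum_{a,b=1}^2G^{(n)}_{ab}(x_1,x_2,z_0)z_a\bar z_b .
\end{equation}
Here $G^{(n)}$ is a real symmetric matrix supported in $\frac23\e_n\le|z_0|\le\frac32\e_n$. These annuli are disjoint.

The function $u_*=\e e^{-\ii\omega_0t}$, with $\omega_0=V(0)\neq0$, solves \eqref{NLS}. The equation linearized at $u_*$ has the form
\[
\ii\pa_tv=\mathsf L(t)v,\qquad\mathsf L=V(D)-{\rm div}(\mathsf g(t,x)\nabla),
\]
with $\mathsf g$ real, symmetric, close to the identity and periodic in time. Its propagator $U(t,t')$ is unitary on $L^2$ and preserves functions of $(x_1,x_2)$. Until Subsection \ref{sub:nonlin} we restrict it to $L^2(\T^2)$. The principal symbol of $\mathsf L$ is then
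\[
h=h_0+G^{(n)}(x,u_*(t))[\xi,\xi],\qquad h_0=\xi_1^2+(\xi_2-\mu(t)\xi_1)^2,\qquad\mu(t)=\e\cos\omega_0t .
\]

\subsection{Transport of densities}
Let $\Op_\hbar(\phi)$ be the Weyl quantization of $\phi(x,\hbar\xi)$, and $\|\cdot\|_{HS}$ the Hilbert--Schmidt norm. We say that $\phi_0$ at time $t_0$ is \emph{transported} to $\phi_1$ at time $t_1$ \emph{with error} $\mathsf e$ if
\[
\limsup_{\hbar\to0}\hbar\,\|U(t_1,t_0)\Op_\hbar(\phi_0)U(t_1,t_0)^*-\Op_\hbar(\phi_1)\|_{HS}\le\mathsf e .
\]
Errors add under concatenation. For $\phi\in C_c^\infty$ one has $\hbar\|\Op_\hbar(\phi)\|_{HS}\to\|\phi\|_{L^2}$, by Riemann sums. So changing a symbol costs the $L^2$ norm of the change.

\begin{lemma}\label{lem:liou}
Let $\phi,\psi\in C_c^\infty([t_0,t_1]\times\T^2\times(\R^2\setminus0))$, and suppose $\{h,\phi\}=0$, where $\{h,\phi\}=\pa_\xi h\cdot\pa_x\phi-\pa_xh\cdot\pa_\xi\phi$. Then $\phi(t_0)$ is transported to $\phi(t_1)$ with error $\int_{t_0}^{t_1}\|\pa_t\phi+\{h,\psi\}\|_{L^2}dt$.
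\end{lemma}

\begin{proof}
The semiclassical Weyl symbol of $\hbar^2\mathsf L$ is $h+\hbar^2(h_2(t,x)+V(\xi/\hbar))$. By (H1), $V(\xi/\hbar)$ has uniformly bounded derivatives away from $\xi=0$. The Weyl calculus \cite[Chapters 4--5]{Zw} therefore gives, for $a\in C_c^\infty$ supported away from $\xi=0$,
\[
\ii[\mathsf L,\Op_\hbar(a)]=\hbar^{-1}\Op_\hbar\{h,a\}+\mathcal R,\qquad\|\mathcal R\|_{HS}=O(1).
\]
Hence $\mathsf K=\Op_\hbar(\phi+\hbar\psi)$ satisfies $\pa_t\mathsf K+\ii[\mathsf L,\mathsf K]=\Op_\hbar(\pa_t\phi+\{h,\psi\})+O_{HS}(1)$. Conjugate by $U$ and integrate.
\end{proof}

\subsection{Capture by a thin wall}
Let $k\in\Z^2\setminus0$ and complete it to a basis $(k',k)$ of $\R^2$. Write $\xi=\zeta k'+pk$, $m=p/\zeta$ and $y=k\cdot x$. Then
\[
h_0=\alpha(t)\zeta^2(m-\nu(t))^2+\tilde\alpha(t)\zeta^2,\qquad\alpha>0,
\]
and $m=\nu(t)$ is the resonance $k\cdot\nabla_\xi h_0=0$.

Let $t_0<t_1<t_2<t_3$, and suppose $\dot\nu\ne0$ on $[t_0,t_3]$. Fix a Gevrey-$2$ function $\beta$ supported in $(t_0,t_3)$, positive on $(t_1,t_2)$, non-positive elsewhere, and with simple zeros at $t_1$ and $t_2$. Fix also a cut-off $W_0\ge0$ supported in $[-1,1]$ with $W_0(0)=1$. For small $\kappa$ set
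\[
\delta=e^{-\kappa^{-1/4}},\qquad\varrho=\kappa^{1/20},\qquad\eta=\varrho\delta,\qquad W(y)=W_0(y/\kappa)\quad(|y|\le\pi),
\]
and extend $W$ periodically. A \emph{profile} is a function $\varphi(\zeta,r)\in C_c^\infty((0,\infty)\times\R)$ which is even in $r$ and independent of $r$ near $r=0$.

\begin{lemma}{\bf (Capture).}\label{lem:capture}
Suppose $h=h_0+\delta\alpha(t)\beta(t)W(y)\zeta^2$ on $[t_0,t_3]$, and let $\varphi$ be a profile. Then $\varphi(\zeta,(m-\nu(t_1))/\eta)$ at time $t_0$ is transported to $\varphi(\zeta,(m-\nu(t_2))/\eta)$ at time $t_3$, with error $o(\sqrt\eta)$ as $\kappa\to0$.
\end{lemma}

\begin{proof}
Constants below do not depend on $\kappa$. Set $\tilde m=m-\nu(t)$ and $\mathsf E=\tilde m^2+\delta\beta W$. For functions of $(\zeta,y,m)$,
\[
\{h,\phi\}=\alpha\zeta\,(\pa_m\mathsf E\,\pa_y\phi-\pa_y\mathsf E\,\pa_m\phi),\qquad\text{and}\qquad\pa_t\mathsf E=\delta\dot\beta W-2\dot\nu\tilde m .
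\]
Let $\tau$ be the distance from $t$ to $\{t_1,t_2\}$.

\smallskip\noindent{\bf The interval $[t_1,t_2]$.} Here $W$ acts as a wall. Write $\varphi(\zeta,r)=\tilde\varphi(\zeta,r^2)$, and let $\tilde\varphi'$ be the derivative in the second variable. Take $\phi=\tilde\varphi(\zeta,\mathsf E/\eta^2)$. Then $\{h,\phi\}=0$, and $\phi(t_i)=\varphi(\zeta,(m-\nu(t_i))/\eta)$ for $i=1,2$. On the support of $\phi$ we have $|\tilde m|\le C\eta$ and $\delta\tau W\le C\eta^2$.

The term $\eta^{-2}\tilde\varphi'\delta\dot\beta W$ of $\pa_t\phi$ is bounded by $C/(\tau+\eta^2/\delta)$, and is supported in a set of measure $C\kappa\eta$. It contributes $C\sqrt{\kappa\eta}\log(1/\eta)\le C\kappa^{1/4}\sqrt\eta$ to the error.

Consider the other term, $-2\eta^{-2}\tilde\varphi'\dot\nu\tilde m$. For $\tau\ge C\eta^2/\delta$ the support of $\phi$ avoids $\{W\ge1/2\}$. Choose a smooth periodic $X(y)$ with $X'=1$ on $\{W<1/2\}$, and let $\psi=\dot\nu(\alpha\zeta\eta^2)^{-1}\tilde\varphi'X$. Then $\{h,\psi\}$ cancels this term exactly. For $\tau\le C\eta^2/\delta$ we take $\psi=0$, and the term contributes $C(\eta^2/\delta)\eta^{-1/2}=C\varrho\sqrt\eta$.

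\smallskip\noindent{\bf The interval $[t_2,t_3]$.} Here $W$ acts as a thin well, and $|\beta|\le C\tau$. Let $I={\rm sign}(\tilde m)\sqrt{\max(\mathsf E,0)}$. Let $b$ be a smooth odd function with $b=0$ on $[-1,1]$ and $b(r)=r$ for $|r|\ge2$. Take
\[
\phi=\varphi\Big(\zeta,\ \frac{\nu(t)-\nu(t_2)}\eta+\varrho\,b\Big(\frac I{\varrho\eta}\Big)\Big),\qquad\psi=0 .
\]
This function is smooth, and $\{h,\phi\}=0$. At $t=t_2$ and $t=t_3$ it differs from $\varphi(\zeta,(m-\nu(t_2))/\eta)$ only where $|\tilde m|\le2\varrho\eta$, hence by $O(\sqrt{\varrho\eta})$ in $L^2$. We compute
\[
\pa_t\phi=\frac{\pa_r\varphi}\eta\Big[\dot\nu(1-b')+b'\Big(\dot\nu\Big(1-\frac{\tilde m}I\Big)+\frac{\delta\dot\beta W}{2I}\Big)\Big].
\]

Since $\dot\nu\neq0$, the first term is supported where $\tau\le C\eta$ and $\mathsf E\le4\varrho^2\eta^2$. For each such time this is a set of measure at most $C(\varrho\eta+\kappa\sqrt{\delta\eta})\le C\varrho\eta$. So the first term contributes $C\sqrt{\varrho\eta}$.

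The second term vanishes where $W=0$. On its support $|I|\ge\varrho\eta$ and $|I+\nu(t)-\nu(t_2)|\le C\eta$, so that $|I|\ge\varrho(\eta+\tau)/C$. Since $|d\tilde m/dI|\le1$, this support has measure at most $C\kappa\eta$. Using $|1-\tilde m/I|\le C\delta\tau/I^2$, we bound the term by $C\delta\eta^{-1}\varrho^{-2}(\eta+\tau)^{-1}$. It contributes
\[
C\varrho^{-3}\log(1/\eta)\sqrt{\kappa\eta}\le C\kappa^{1/10}\sqrt\eta .
\]

The interval $[t_0,t_1]$ is treated in the same way, with $t_1$ in place of $t_2$. Lemma \ref{lem:liou} gives the result.
\end{proof}

\subsection{The acceleration cycle}
In each period $[0,2\pi/|\omega_0|]$ we insert two walls.

In the first half period we take $k=(0,1)$ and $\zeta=\xi_1$. The resonant value of the slope $\xi_2/\xi_1$ is $\mu(t)$. We let $t_0,\dots,t_3$ be the times at which it equals $\frac34\e,\frac12\e,-\frac12\e,-\frac34\e$.

In the second half period we take $k=(1,q)$, $\zeta=q\xi_1-\xi_2$ and $p=\xi_1$. The resonant slope is now $\mu-1/(q-\mu)$, which increases from below $-\e$ to above $0.8\e$. We let $t_0,\dots,t_3$ be the times at which it equals $-\frac34\e,-\frac12\e,\frac12\e,\frac34\e$.

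Outside these two intervals $h=h_0$, and functions of $\xi$ are transported to themselves without error.

The two systems of coordinates $(\zeta,m)$ are related by a map $(\zeta,m)\mapsto(\zeta\,a(m),\tilde a(m))$, with $a>0$ and $\tilde a'\neq0$. Freeze $a$ and linearize $\tilde a$ at $m_*$. Then a function $\varphi(\zeta,(m-m_*)/\eta)$ takes the same form in the other coordinates, with a rescaled profile independent of $\eta$, up to $O(\eta^{3/2})$ in $L^2$.

So Lemma \ref{lem:capture} can be applied repeatedly. The first wall takes the slope from $\e/2$ to $-\e/2$ at constant $\xi_1$. The second takes it back at constant $q\xi_1-\xi_2$. In one period $\xi_1$ is multiplied by
\[
\frac{q+\e/2}{q-\e/2}\ge1+\frac{\e^2}{10}.
\]

Let $T_n$ consist of $\lceil30\e^{-2}\log(1/\e)\rceil$ periods. Start from
\[
\phi_0=\varphi\big(\xi_1,(\xi_2/\xi_1-\e/2)/\eta\big),
\]
with a non-zero profile supported in $1\le\xi_1\le2$. Its $L^2$ norm is comparable to $\sqrt\eta$. At time $T_n$ it is transported, with error $o(\sqrt\eta)$, to a function of $\xi$ supported in $\xi_1\ge\e^{-2}$. We fix $\kappa=\kappa_n$ so small that this error is less than $\frac15\|\phi_0\|_{L^2}$.

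For small $\hbar$ we then have
\[
\|\Pi_{<\e^{-2}/\hbar}\,U(T_n,0)\phi_0(\hbar D)\|_{HS}\le\tfrac14\|\phi_0(\hbar D)\|_{HS}.
\]
Expand both norms in the Fourier basis. For every small $\hbar$ we find $j\in\Z^2$ with
\begin{equation}\label{mode}
1/\hbar\le|j|\le3/\hbar,\qquad\|\Pi_{<\e^{-2}/\hbar}\,U(T_n,0)e^{\ii j\cdot x}\|_0\le1/4 .
\end{equation}

To define $G^{(n)}(x,z_0)$, evaluate the two wall terms at the time $t$, modulo the period, given by $z_0/|z_0|=e^{-\ii\omega_0t}$. Then multiply by a cut-off in $|z_0|/\e$ which equals $1$ at $1$. The derivatives of order $l$ of $G^{(n)}$ are bounded by $\delta\,C_n^{l+1}\kappa^{-l}l!^2$. We also require $\kappa_n\le C_n^{-4}$ and $\delta\le4^{-n}$. Since $\delta^{1/2}\kappa^{-5(l+1)/4}\le C^{l+1}l!^5$, these derivatives are at most $2^{-n}C^{l+1}l!^7$, with $C$ independent of $n$. Hence \eqref{Fex} satisfies (H2) with $\sigma=7$.

\subsection{Back to the non-linear equation}\label{sub:nonlin}
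Fix $n$. Let $\mathsf w(|j|)$ be the Fourier weight of the norm $\|\cdot\|$, that is $\langle j\rangle^s$ or $e^{|j|^\vartheta}$. With $j$ as in \eqref{mode}, take
\[
u_0=\e+\epsilon_je^{\ii j\cdot x},\qquad\epsilon_j=\e/\mathsf w(|j|),
\]
so that $\|u_0\|\le2\e$. Suppose that a solution with $\|u(t)\|\le1$ exists on $[0,T_n]$.

Then $v=u-u_*$ is bounded in $H^{s_0}$, uniformly in $\hbar$. By interpolation,
\[
\|\ii\pa_tv-\mathsf Lv\|_0\le C\|v\|_{W^{2,\infty}}^2\le C\|v\|_0^{3/2}.
\]
The propagator $U$ is unitary, $T_n$ is fixed, and $\epsilon_j\to0$ as $\hbar\to0$. Duhamel's formula and a continuity argument give
\[
\|v(T_n)-\epsilon_jU(T_n,0)e^{\ii j\cdot x}\|_0\le CT_n\epsilon_j^{3/2}=o(\epsilon_j).
\]
By \eqref{mode}, for $\hbar$ small,
\[
\|u(T_n)\|\ge\frac\e2\,\frac{\mathsf w(\e^{-2}/\hbar)}{\mathsf w(3/\hbar)}>1 .
\]
This contradiction proves Theorem \ref{thm:inst}. \qed

\end{document}
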